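\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\zb}{\bar z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Span}{Span}
\begin{document}
\title{\bf On Willmore surfaces in spheres with prescribed monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf Abstract}
\end{center}

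In this paper we study the monodromy problem for Willmore surfaces on a fixed compact Riemann surface of genus at least two. The answer depends on the parity of the dimension of the ambient sphere $S^n$. If $n\geq4$ is even, every representation of the fundamental group in the M\"obius group is the monodromy of an unbranched conformal Willmore immersion. If $n$ is odd, almost no irreducible representation is.

For almost every irreducible representation we also classify the solutions: all of them are projections of holomorphic twistor curves. The main step is to show that, for generic monodromy, a harmonic map with nilpotent differential is of finite uniton type. This also extends Calabi's theorem on minimal two-spheres to higher genus and generic monodromy.

\medskip
\noindent{\bf Keywords:} Willmore surfaces; monodromy; closing conditions; twistor curves; finite uniton type.

\section{Introduction}

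A Willmore surface with non-trivial topology is usually constructed on the universal cover $\tilde M$ of a Riemann surface $M$, where the fundamental group acts as a group of symmetries. Dorfmeister and Wang \cite{DW} worked out the loop group description of such symmetries and showed that the potential can be chosen invariant. What remains is a condition on the monodromy matrices $\chi(\gamma,\lambda)$, $\gamma\in\pi_1(M)$. They have to be real on the unit circle and to take prescribed values $\rho(\gamma)$ at $\lambda=1$. Trivial $\rho$ gives closed surfaces in $S^n$. Other representations arise, for instance, from closed Willmore surfaces in conformally flat manifolds.

This leads to two questions. Which representations $\rho$ occur on a given compact Riemann surface, and what are the corresponding surfaces?

In genus zero the surfaces were classified by Bryant \cite{Br84} in $S^3$, by Ejiri \cite{Ej}, Musso \cite{Mu} and Montiel \cite{Mo} in $S^4$, by Ma, Wang and Wang \cite{MWW} in $S^5$, and recently by Ma, Pedit and Wang \cite{MPW} in every $S^n$. The model for these results is Calabi's theorem \cite{Ca} on minimal two-spheres. The proofs use the vanishing of holomorphic differentials. In higher genus this is available only under extra assumptions, such as a restriction on the degree of the normal bundle \cite{LP}. As to existence, every compact Riemann surface admits minimal, hence Willmore, immersions into even-dimensional spheres, by Bryant \cite{Br82} and Hano \cite{Ha}; see also \cite{Can}. These results concern trivial $\rho$. The model for general $\rho$ is the theorem of Gallo, Kapovich and Marden \cite{GKM} on equivariant immersions into $S^2$, in which the conformal structure cannot be prescribed.

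We answer both questions for generic $\rho$, on every compact Riemann surface of genus $g\geq2$ and in every codimension. In even dimensions we answer the first question for all $\rho$.
\begin{itemize}
\item If $n\geq4$ is even, every $\rho$ is the monodromy of conformal Willmore immersions $\tilde M\to S^n$.
\item If $n$ is odd, the irreducible $\rho$ which occur lie in a countable union of submanifolds of codimension at least $g-1$.
\item If $n$ is even and $\rho$ is irreducible and lies outside such a set, every Willmore immersion with monodromy $\rho$ comes from a holomorphic twistor curve.
\end{itemize}
So genericity of the monodromy takes over the role which genus zero plays in the classical theorems.

Section 2 contains the notation and some basic results, and the theorems are stated in Section 3. In Section 4 we determine the surfaces whose monodromy does not depend on $\lambda$. Here we use polynomial extended solutions and their filtrations, in the spirit of \cite{Uh,BG}.

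In Section 5 we prove that the monodromy is generically independent of $\lambda$. If it is not, a spectral curve appears at $\lambda=0$. We show that the holomorphic one-forms on this curve produce more cohomology classes than the space of representations has room for. Spectral curves of this kind were found by Schulz \cite{Sch} for nilpotent Higgs bundles. The relation between Goldman's symplectic form and the intersection form of a spectral curve is familiar from WKB analysis, see e.g.\ \cite{BK}. Symplectic forms on spaces of associated families are studied in \cite{BBHR}.

Section 6 contains the existence proof. It starts from a dimension count of the kind used for generic opers in \cite{BKS} (see also \cite{Ar}). We then remove the branch points by a transformation of twistor curves. Two technical lemmas are proved in the appendix.

{\it Throughout this paper $M$ is a fixed compact connected Riemann surface of genus $g\geq2$. Immersions are conformal and unbranched unless stated otherwise. A subspace is called isotropic if the complex bilinear form vanishes identically on it.}

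\section{Review of basic notation and basic results}

\subsection{Equivariant harmonic maps into Grassmannians}

Let $G$ be the identity component of $O(r_1,r_2)$, where $r=r_1+r_2\geq3$. For $\rho:\pi_1(M)\to G$ let $E$ be the complexification of the flat bundle $\tilde M\times_\rho\R^r$. It carries a flat connection $\nabla$, a bilinear form $(\,,)$ and a conjugation. The $(0,1)$-part of $\nabla$ makes it a holomorphic bundle.

A $\rho$-equivariant map from $\tilde M$ to a Grassmannian of non-degenerate subspaces of $\R^r$ is the same as a real non-degenerate subbundle $V\subset E$. Let $\sigma=1$ on $V$ and $\sigma=-1$ on $V^\perp$. Write $\nabla=D+\Phi'+\Phi''$, where $D$ commutes with $\sigma$, and where the $(1,0)$-form $\Phi'=\Phi_zdz$ and its conjugate $\Phi''$ anticommute with $\sigma$. The map $V$ is harmonic if and only if
\begin{equation}\label{family}
\nabla^\lambda=D+\lambda^{-1}\Phi'+\lambda\Phi''
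\end{equation}
is flat for all $\lambda\in\C^*$, see \cite{DPW}. We have
\begin{equation}\label{twist}
\sigma\nabla^\lambda\sigma=\nabla^{-\lambda},\qquad \overline{\nabla^\lambda}=\nabla^{1/\bar\lambda}.
\end{equation}
The monodromy matrices $\chi(\gamma,\lambda)$ of $\nabla^\lambda$ are holomorphic on $\C^*$, and $\chi(\gamma,1)=\rho(\gamma)$.

\begin{definition}
The harmonic map $V$ is {\em nilpotent} if $\Phi_z$ is nilpotent at every point. It has {\em constant monodromy} if $\tr\chi(\gamma,\lambda)$ is independent of $\lambda$ for every $\gamma\in\pi_1(M)$.
\end{definition}

The $(0,1)$-parts of the $\nabla^\lambda$ are holomorphic in $\lambda\in\C$. They define a holomorphic vector bundle $\CV$ over $M\times\C$. The operator $\lambda\nabla^\lambda_z$ acts on holomorphic sections of $\CV$ and induces $\Phi_z$ at $\lambda=0$.

\subsection{Willmore surfaces and twistor curves}

Let $G=SO^+(1,n+1)$ and identify $S^n$ with the projective light cone. We say that an immersion $y:\tilde M\to S^n$ has {\em monodromy} $\rho$ if $y(\gamma.z)=\rho(\gamma)y(z)$ for all $\gamma\in\pi_1(M)$. We then regard $y$ as a real null line subbundle of $E$.

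We recall the following facts from \cite{BPP,Ej}; see also \cite[Section 2]{MPW}. Let $Y$ be the lift of $y$ with $|dY|^2=|dz|^2$. The conformal Gauss map is $V=\Span\{Y,Y_z,Y_{\zb},Y_{z\zb}\}$. The Schwarzian $s$ and the Hopf differential $\kappa\in V^\perp$ are defined by the first of the equations
\begin{equation}\label{structure}
Y_{zz}=-\tfrac s2Y+\kappa,\qquad
\psi_z=D_z\psi+2(\psi,D_{\zb}\kappa)Y-2(\psi,\kappa)Y_{\zb}\quad(\psi\in V^\perp).
\end{equation}
By the Codazzi equation $D_{\zb}D_{\zb}\kappa+\frac{\bar s}2\kappa$ is real. The immersion is Willmore if and only if this vector vanishes, and also if and only if $V$ is harmonic. The Ricci equation reads
\[
[D_{\zb},D_z]\psi=2(\psi,\kappa)\bar\kappa-2(\psi,\bar\kappa)\kappa,
\]
and the Willmore energy is $\mathcal W(y)=2i\int_M(\kappa,\bar\kappa)\,dz\wedge d\zb$. By \eqref{structure},
\begin{equation}\label{strong}
\Phi_z(V^\perp)\ \hbox{ is isotropic.}
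\end{equation}
Since $\Phi_z$ is skew, this gives $\Phi_z^2=0$ on $V^\perp$, so $\Phi_z^3=0$. Hence conformal Gauss maps of Willmore immersions are nilpotent.

\begin{definition}
The immersion $y$ is of {\em twistor type} if the bundle $V^\perp$ over $M$ carries a $D$-parallel orthogonal complex structure $J$ with $J\kappa=i\kappa$.
\end{definition}

In this case $n$ is even and $y$ is totally isotropic. Moreover $y$ is Willmore, because the real vector $D_{\zb}D_{\zb}\kappa+\frac{\bar s}2\kappa$ lies in the $i$-eigenspace of $J$. These surfaces are the equivariant form of the first class in the classification of \cite{MPW}. Their description by twistor curves is due to \cite{Ej,MPW}. We prove it in the form which we need.

Let $n=2m$. The Hermitian form $(a,\bar a)$ is non-negative on an isotropic subspace of $\C^{2m+2}$, and it vanishes there only on multiples of real null vectors. Indeed, the real and imaginary parts of an isotropic vector are orthogonal and have the same length. So an isotropic subspace contains at most one real null line. A maximal isotropic subspace $I$ contains exactly one, since otherwise $I\oplus\bar I$ would be positive definite. We denote this line by $y_I=I\cap\bar I$.

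For a holomorphic maximal isotropic subbundle $I\subset E$ put
\[
\beta(a,b)=(\nabla_za,b),\qquad a,b\in I .
\]
Then $\beta\,dz$ is a holomorphic section of $K_M\otimes\Lambda^2I^*$. We call $I$ a {\em null curve} if $\rk\beta\leq2$, and {\em unramified} if in addition $\beta$ has no zeros. If $Y$ spans $y_I$, then $Y_{\zb}\in I$ and hence $Y_z\in\bar I$. Therefore at every point
\begin{equation}\label{critical}
dy_I=0\iff Y_z\in I\iff\beta(Y,\cdot)=0 .
\end{equation}

\begin{lemma}\label{twistor}
Let $I$ be a null curve such that $\beta(Y,\cdot)$ has no zeros. Then $y_I$ is an immersion of twistor type, and
\[
\mathcal W(y_I)=2\pi(2g-2-\deg I).
\]
Every immersion of twistor type arises in this way.
\end{lemma}

\begin{proof}
The map $y_I$ is conformal because $Y_{\zb}\in I$, and it is an immersion by \eqref{critical}. Let $F=\ker\beta$, a holomorphic subbundle of rank $m-1$. Since $\beta(Y,Y_{\zb})=(Y_z,Y_{\zb})\neq0$, we have $I=\Span\{Y,Y_{\zb}\}\oplus F$. For $f\in F$,
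\[
(f,Y_z)=-\beta(f,Y)=0,\qquad (f,Y_{z\zb})=-\beta(f,Y_{\zb})=0 .
\]
Thus $F\subset V^\perp$ and $V^\perp=F\oplus\bar F$. The inclusions $\nabla_{\zb}F\subset F$ and $\nabla_zF\subset I$ show that $F$ is $D$-parallel, and $Y_{\zb\zb}\in I$ shows that $\bar\kappa\in F$. So we can put $J=-i$ on $F$ and $J=i$ on $\bar F$. The trace of the Ricci equation over $F$ gives $\mathcal W=-2\pi\deg F$. Finally $\beta$ identifies $\Lambda^2(I/F)$ with $K_M$.

Conversely, given $J$, let $F$ be its $(-i)$-eigenbundle. By \eqref{structure} and its conjugate, $I=\Span\{Y,Y_{\zb}\}\oplus F$ is holomorphic and $\ker\beta=F$.
\end{proof}

\subsection{Representations, families and cohomology}

Let $\CR\subset\mathrm{Hom}(\pi_1(M),G)$ be the set of representations which are irreducible on $\C^r$. It is open. It is non-empty, because $\pi_1(M)$ maps onto a free group of rank two and $G$ has dense two-generator subgroups. By \cite{Go}, $\CR$ is a real analytic manifold whose tangent space at $\rho$ maps onto $H^1(M,\mathfrak g_\rho)$. This cohomology space has dimension
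\[
h=(2g-2)\dim G
\]
and carries the symplectic form
\[
\Omega(\alpha,\alpha')=\int_M\tr(\alpha\wedge\alpha').
\]

The next two lemmas are proved in Section 7.

\begin{lemma}\label{families}
The pairs $(\rho,V)$, with $\rho\in\CR$ and $V$ a nilpotent $\rho$-equivariant harmonic map, are covered by countably many families $(\rho_t,V_t)_{t\in P}$ of such pairs with the following properties.

(1) $P$ is a connected real analytic manifold, and $t\mapsto\rho_t$ is analytic of constant rank.

(2) The bundles can be identified so that $E$, $(\,,)$ and $V$ do not depend on $t$, and so that the flat connections $\nabla_t$ extend, locally in $t$, to a holomorphic family of smooth connections.
\end{lemma}

\begin{lemma}\label{formal}
Let $\nabla^\lambda$ be a family of flat connections of the form \eqref{family} on any complex vector bundle $U$ over $M$. No reality condition is assumed.

(1) Put $\lambda=\tau^k$, and consider the complex of formal Laurent series in $\tau$ whose coefficients are smooth $U$-valued forms. In each degree its cohomology has the same dimension over $\C((\tau))$ as the cohomology of $\nabla^\lambda$ has over $\C$, for all small $\lambda\neq0$.

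(2) If $\nabla^\lambda$ has non-zero parallel sections for all small $\lambda\neq0$, then there is a family of parallel sections which is holomorphic at $\lambda=0$ and not identically zero.
\end{lemma}

\section{Willmore immersions with prescribed monodromy}

In even-dimensional spheres the monodromy problem has no obstruction.

\begin{theorem}\label{existence}
Let $n\geq4$ be even. Every homomorphism $\rho:\pi_1(M)\to SO^+(1,n+1)$ is the monodromy of Willmore immersions $\tilde M\to S^n$ of twistor type and of arbitrarily large energy.
\end{theorem}
\begin{proof} See Section 6. \end{proof}

We call a subset of $\CR$ {\em thin} if it is contained in a countable union of real analytic submanifolds of codimension at least $g-1$. A thin set is meagre and has measure zero.

\begin{theorem}\label{classification}
Let $n\geq3$ and $G=SO^+(1,n+1)$. There is a thin set $\CE\subset\CR$ such that the following holds for every $\rho\in\CR\setminus\CE$.

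(1) If $n$ is odd, there is no Willmore immersion $\tilde M\to S^n$ with monodromy $\rho$.

(2) If $n$ is even, the Willmore immersions $\tilde M\to S^n$ with monodromy $\rho$ are exactly the projections $y_I$ of null curves described in Lemma \ref{twistor}. In particular, their energies lie in $2\pi\mathbb Z$.
\end{theorem}
\begin{proof} Combine Theorems \ref{nilpotent} and \ref{constant} below with Lemma \ref{twistor}. \end{proof}

\begin{corollary}
Let $n\geq3$. Every representation of $\pi_1(M)$ in $SO^+(1,n+1)$ is the monodromy of a Willmore immersion of $\tilde M$ if and only if $n$ is even.
\end{corollary}

The result behind Theorem \ref{classification} holds for real Grassmannians of any signature.

\begin{theorem}\label{nilpotent}
Let $G$ be as in Section 2.1. There is a thin set $\CE\subset\CR$ such that, for $\rho\in\CR\setminus\CE$, every nilpotent $\rho$-equivariant harmonic map has constant monodromy.
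\end{theorem}
\begin{proof} See Section 5. \end{proof}

It also applies to minimal surfaces. Let $G=SO(n+1)$, and let $f:\tilde M\to S^n$ be an equivariant branched minimal immersion, i.e.\ a non-constant weakly conformal harmonic map. Then $V=\R f$ is harmonic, and $(f_z,f_z)=0$ gives $\Phi_z^3=0$. The map $f$ is {\em superminimal} if $f^*TS^n=V^\perp$ carries a parallel orthogonal complex structure $J$ with $Jf_z=if_z$.

\begin{theorem}\label{calabi}
Let $n\geq2$ and $G=SO(n+1)$. There is a thin set $\CE\subset\CR$ such that, for $\rho\in\CR\setminus\CE$, every $\rho$-equivariant branched minimal immersion $\tilde M\to S^n$ is superminimal. For these $\rho$, such an immersion exists if and only if $n$ is even.
\end{theorem}
\begin{proof} Theorems \ref{nilpotent} and \ref{constant} give everything except existence for even $n$, which is proved in Section 6.1. \end{proof}

\begin{remark}
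The set $\CE$ depends on the conformal structure of $M$, and Theorem \ref{classification} makes no statement about an individual representation. In particular, it does not classify closed surfaces in $S^n$, for which $\rho$ is trivial. On the other hand, its proof uses only \eqref{strong}. So part (1) also excludes branched Willmore surfaces whose conformal Gauss map extends smoothly across the branch points.
\end{remark}

\section{Harmonic maps with constant monodromy}

\begin{theorem}\label{constant}
Let $\rho\in\CR$. Let $V$ be either

(a) the conformal Gauss map of a Willmore immersion into $S^n$ with monodromy $\rho$, or

(b) the line $\R f$, for a $\rho$-equivariant branched minimal immersion $f$ into $S^n$.

\noindent Assume that $V$ has constant monodromy. Then $n$ is even, and $V^\perp$ carries a $D$-parallel orthogonal complex structure $J$ with $J\Phi_zv=i\Phi_zv$ for all $v\in V$. So the surface is of twistor type in case (a), and superminimal in case (b).
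\end{theorem}

\begin{proof}
(1) {\it The extended solution.} A representation with the same character as an irreducible one is isomorphic to it. So the parallel homomorphisms $(E,\nabla^\lambda)\to(E,\nabla)$ form a line which depends holomorphically on $\lambda$. By Schur's lemma this line contains exactly two orthogonal elements $\pm T(\lambda)$. We continue $T$ over the universal cover of $\C^*$, starting from $T(1)=\mathrm{id}$.

By \eqref{twist} and continuity, $T$ is real for $|\lambda|=1$ and takes values in $G$ in each fibre. Moreover $T(e^{i\pi}\lambda)=\varepsilon T(\lambda)\sigma$ with $\varepsilon=\pm1$. Applying this twice shows that $T$ is single-valued. Putting $\lambda=1$ gives $\varepsilon\sigma\in G$. Now $-\sigma$ reverses the time orientation in case (a) and has determinant $-1$ in case (b). Hence $\varepsilon=1$ and $\det\sigma=1$. So $n$ is even and
\begin{equation}\label{parity}
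T(-\lambda)=T(\lambda)\sigma .
\end{equation}

By Lemma \ref{formal}(2), applied to the bundle of homomorphisms, some multiple $c(\lambda)T(\lambda)$ with $c\not\equiv0$ is holomorphic at $\lambda=0$. Its product with its adjoint is $c^2$. So $c$ is holomorphic at $0$, and $T$ has at most a pole there. Since $T(1/\bar\lambda)=\overline{T(\lambda)}$, it follows that $T$ is a Laurent polynomial. Let $\ell$ be its degree. By \eqref{parity}, $\ell\geq1$.

(2) {\it The filtration.} Let $\F$ be the field of meromorphic germs at a point of $M$. Consider the two self-dual lattices
\[
\Lambda=\CV\otimes\F[[\lambda]],\qquad \Lambda'=T^{-1}(E\otimes\F[[\lambda]])
\]
in $\CV\otimes\F((\lambda))$, and put
\[
W_j=\{(\lambda^{-j}Ts)|_{\lambda=0}\ :\ s\in\Lambda\cap\lambda^j\Lambda'\}.
\]
These spaces define holomorphic subbundles $W_j\subset W_{j+1}$ of $E$ over $M$. Since $\lambda\nabla_z^\lambda$ preserves $\Lambda$ and $T$ is parallel, $\nabla_zW_j\subset W_{j+1}$.

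Choose a basis $s_a$ of $\Lambda$ such that the $\lambda^{-w_a}s_a$ form a basis of $\Lambda'$. Then $r_j=\rk W_j/W_{j-1}$ is the number of $w_a$ equal to $j$. Self-duality gives
\[
r_j=r_{-j},\qquad W_j^\perp=W_{-j-1},\qquad W_{-\ell}\neq0,\qquad W_{\ell-1}\neq E .
\]
Furthermore
\[
W_j/W_{j-1}\cong(\Lambda\cap\lambda^j\Lambda')\big/(\lambda\Lambda\cap\lambda^j\Lambda'+\Lambda\cap\lambda^{j+1}\Lambda').
\]
The right side is the $j$-th graded piece of the filtration of $\Lambda/\lambda\Lambda=V\oplus V^\perp$ by the images of the $\Lambda\cap\lambda^j\Lambda'$. The involution $s\mapsto\sigma s(-\lambda)$ acts on $\Lambda/\lambda\Lambda$ by $\sigma$. By \eqref{parity} it acts on the $j$-th piece by $(-1)^j$. Therefore
\begin{equation}\label{even}
\sum_{j\ \mathrm{even}}r_j=\rk V .
\end{equation}

(3) {\it We have $\ell=1$.} Suppose that $\ell\geq2$. Then $0\neq W_1\neq E$. By irreducibility $W_1$ is not parallel, so $r_2=r_{-2}\geq1$. In case (b) this contradicts \eqref{even}. In case (a) it gives $r_0\leq2$.

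The bundle $W_{-1}$ is non-zero and isotropic, and $W_{-1}^\perp=W_0$. Let $a,b$ be sections of $W_{-1}$, represented by $s,s'\in\Lambda\cap\lambda^{-1}\Lambda'$. We may replace $s,s'$ by their odd parts under the involution, so that $s(0),s'(0)\in V^\perp$. The sections $\lambda\nabla^\lambda_zs$ and $\lambda\nabla^\lambda_zs'$ lie in $\Lambda\cap\Lambda'$. Evaluating their scalar product at $\lambda=0$ and using \eqref{strong}, we obtain
\[
(\nabla_za,\nabla_zb)=(\Phi_zs(0),\Phi_zs'(0))=0 .
\]
So $W=W_{-1}+\nabla_zW_{-1}$ is isotropic. It is larger than $W_{-1}$, by irreducibility. Since $r_0\leq2$, it follows that $W$ is maximal isotropic and contains $W_{-1}$ with corank one. The skew form $(\nabla_za,b)$ on $W$ has $W_{-1}$ in its kernel, so it vanishes. Hence $W$ is parallel, a contradiction.

(4) {\it The complex structure.} As $\ell=1$, \eqref{parity} shows that $T=\mathrm{id}$ on $V$ and that $T(e^{i\theta})=\cos\theta+J\sin\theta$ on $V^\perp$, with $J=T(i)$. Since $T$ is orthogonal for all $\theta$, $J$ is an orthogonal complex structure. The blocks of the equation $\nabla\circ T=T\circ\nabla^\lambda$ give $DJ=0$ and $T(\lambda)\Phi_zv=\lambda\Phi_zv$ for $v\in V$. Now put $\lambda=i$. The last statement follows from $\Phi_zY_z=\kappa$ and $\Phi_zf=f_z$.
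\end{proof}

\section{Constancy of the monodromy for generic representations}

In this section we prove Theorem \ref{nilpotent}.

\subsection{The basic setting}

Let $\CE$ be the union of the images of those families in Lemma \ref{families} whose rank is at most $\dim\CR-(g-1)$. This set is thin.

Let $V$ be a nilpotent harmonic map with monodromy $\rho\in\CR\setminus\CE$. Then $(\rho,V)$ belongs to a family whose tangent vectors span a subspace of codimension at most $g-2$ in $H^1(M,\mathfrak g_\rho)$. This subspace contains a symplectic subspace of codimension at most $2g-4$. So there is a subfamily with parameters $t_1,\dots,t_b$, passing through $(\rho,V)$ at $t=0$, such that
\begin{equation}\label{many}
b\geq h-2g+4
\end{equation}
and such that the closed forms
\[
\alpha_i=\partial_i\nabla^\lambda_t=\lambda^{-1}\partial_i\Phi'+\partial_iD+\lambda\,\partial_i\Phi'',\qquad\partial_i=\partial/\partial t_i,
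\]
have an invertible Gram matrix $\Omega(\alpha_i,\alpha_j)$ at $t=0$, $\lambda=1$.

{\it This Gram matrix does not depend on $\lambda$.} Indeed, the coefficients of $\lambda^{\pm2}$ vanish by type. The coefficients of $\lambda^{\pm1}$ are traces of endomorphisms which anticommute with $\sigma$.

We extend the family holomorphically to a small ball $B\subset\C^b$. Flatness, the types of $\Phi'$ and $\Phi''$, the nilpotency of $\Phi'$ and the first equation of \eqref{twist} persist. We take $B$ so small that for all $t\in B$ the Gram matrix is invertible and $\nabla_t$ is irreducible. For each $t\in B$ the adjoint bundle then has $H^0=H^2=0$ and $\dim H^1=h$, for all $\lambda$ outside a discrete subset of $\C^*$. The bundle $\CV$ now lives on $M\times B\times\C$. We write $\nabla_z$ for the $z$-component of $\nabla_t^\lambda$.

Let $o(j)\geq0$ be the least integer such that $\nabla_z^i\CV\subset\lambda^{-o(j)}\CV$ for all $i\leq j$. It does not depend on the coordinate $z$. By the identity theorem it can be computed over the field $\F$ of meromorphic germs at any one point of $M\times B$.

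By the cyclic vector theorem \cite[II.1.3]{De}, $\CV\otimes\F((\lambda))$ has a basis of the form $v,\nabla_zv,\dots,\nabla_z^{r-1}v$. Write $\nabla_z^rv=\sum_{i=1}^rc_i\nabla_z^{r-i}v$, and define the {\em slope}
\[
a=\frac pk=\max\Big\{0,\ \max_i\frac{-\mathrm{ord}_\lambda\,c_i}{i}\Big\},
\]
with $p,k$ coprime. Put
\[
\lambda=\tau^k,\qquad\CD=\tau^p\nabla_z .
\]
The $\F[[\tau]]$-lattice spanned by $v,\CD v,\dots,\CD^{r-1}v$ is $\CD$-stable. If $a>0$, then modulo $\tau$ the operator $\CD$ acts on it by a companion matrix which is not nilpotent. Any two lattices are commensurable, so in all cases
\begin{equation}\label{growth}
o(j)=aj+O(1).
\end{equation}
Since $\Phi_z$ is nilpotent, $(\lambda\nabla_z)^r\CV\subset\lambda\CV$. Hence $o(rj)\leq(r-1)j$, and
\begin{equation}\label{less}
0\leq p<k .
\end{equation}

We pull $\CV$ back to $M\times B\times\C_\tau$. By \eqref{growth} all $\CD^j\CV$ lie in $\tau^{-c}\CV$ for one integer $c$. By the Noether property of coherent sheaves \cite{GR}, $\sum_j\CD^j\CV$ is coherent. It does not depend on the coordinate $z$.

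Let $\CL\subset\tau^{-c}\CV$ be its double dual. This consists of the sections which belong to $\sum_j\CD^j\CV$ outside a set of codimension two. So $\CL$ is $\CD$-stable, and $\CL=\CV$ for $\tau\neq0$. A reflexive sheaf is locally free outside an analytic set of codimension at least three \cite[II.1.1]{OSS}. For $\CL$ this set lies in $\{\tau=0\}$ and has dimension less than $b$. So its projection to $B$ is a proper analytic subset. Hence there is a ball $B'\subset B$ such that $\CL$ is a vector bundle over $M\times B'\times\C_\tau$.

\subsection{The claim}

{\em Claim: The slope $a$ is zero.}

\medskip
Assume that this has been proved. Then $\nabla_z$ is a holomorphic connection on $\CL$, also at $\lambda=0$. So $\tr\chi_t(\gamma,\lambda)$ is holomorphic at $\lambda=0$ for $t\in B'$. The coefficients of the negative powers of $\lambda$ in its Laurent series are holomorphic functions on $B$. They vanish on $B'$, and therefore also at $t=0$. At $t=0$ the second equation of \eqref{twist} shows that the trace is holomorphic at $\lambda=\infty$ as well. Hence it is constant, which proves Theorem \ref{nilpotent}.

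\medskip
{\bf Outline of the proof of the Claim.} Suppose that $p\geq1$.

{\bf Step 1:} We attach to $\CL$ a spectral curve $\Sigma$ and formal parallel projections.

{\bf Step 2:} From holomorphic one-forms on $\Sigma$ we construct $2g-2$ formal closed forms on $M$ with a constant invertible Gram matrix.

{\bf Step 3:} We show that these forms are orthogonal to the $\alpha_i$ modulo $\tau$. By \eqref{many} this gives more than $h$ independent cohomology classes.

\subsection{Proof of Step 1}

The operator $\CD\,dz$ induces a holomorphic endomorphism-valued one-form $\Psi$ on $\CL|_{\tau=0}$. It is not nilpotent, for otherwise $\CD^r\CL\subset\tau\CL$, contrary to \eqref{growth}.

Consider the points of $M\times B'$ where $x\det(x-\Psi)$ has fewer distinct roots than it has generically. They form a proper analytic subset. After replacing $B'$ by a smaller ball, this set is a disjoint union of graphs $z=z_j(t)$. Fix $t_0\in B'$, and let $M^\circ$ be the complement of the points $z_j(t_0)$.

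The distinct non-zero eigenvalues $\eta\in T^*M$ of $\Psi$ at $t_0$ form a finite unramified cover $\Sigma^\circ\to M^\circ$. Let $\Sigma$ be its compactification, a compact Riemann surface which may be disconnected. The multiplicity $e\geq1$ of $\eta$ is constant on each component.

The eigenvalue $\eta$ is a tautological one-form on $\Sigma^\circ$. Locally it continues holomorphically in $t$, and we let $\partial_i\eta$ be its derivative at $t_0$, with $z$ fixed. {\it The forms $\partial_i\eta$ extend holomorphically to $\Sigma$.} To see this, note that eigenvalues are bounded. So near a puncture $\eta=H(w,t)\,dz$, where $w=(z-z_j(t))^{1/d}$ is a coordinate on $\Sigma$ and $H$ is holomorphic. Then
\[
\partial_i\eta=(\partial_iH)\,dz-(\partial_iz_j)\,dH,
\]
which is holomorphic in $w$.

Near a point of $M^\circ\times\{t_0\}$, the formal completion of $\CL$ along $\tau=0$ has a unique $\CD$-stable decomposition $\bigoplus\CL_\eta$ which lifts the generalized eigenspaces of $\Psi$. Here the eigenvalue $0$ is included. We recall the classical argument.

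In a frame adapted to the eigenspaces, $\CD=\tau^p\partial_z+\Psi_z+O(\tau)$. Since $p\geq1$, the gauge transformation $1+\tau^jX$ changes the coefficient of $\tau^j$ by $[\Psi_z,X]$ and leaves the lower ones unchanged. As $\mathrm{ad}\,\Psi_z$ is invertible on the off-diagonal blocks, these blocks can be removed order by order. The coefficients stay holomorphic in $(z,t)$. Uniqueness holds because the leading coefficient of a parallel map between summands intertwines the restrictions of $\Psi$. So it vanishes if the eigenvalues differ.

Let $\Pi(\eta)$ be the projection onto $\CL_\eta$. We regard it as a formal Laurent series in $\tau$ whose coefficients are smooth endomorphisms of $E$. Its pole order is uniformly bounded, it commutes with $\nabla^\lambda$, and $\tr\Pi(\eta)=e$.

The same leading coefficient argument shows that the parallel form $(\,,)$ pairs $\CL_\eta$ with $\CL_{\eta'}$ trivially unless $\eta+\eta'=0$. So $-\eta$ is an eigenvalue whenever $\eta$ is, and the adjoint of $\Pi(\eta)$ is
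\begin{equation}\label{adjoint}
\Pi(\eta)^*=\Pi(-\eta).
\end{equation}

Next let $\zeta^{2k}=1$, say $\zeta^k=(-1)^\epsilon$, and put $(\iota s)(\tau)=\sigma^\epsilon s(\zeta\tau)$. By \eqref{twist}, $\iota$ commutes with $\nabla^\lambda$. It preserves $\CV$ and $\CL$, and $\CD\iota=\zeta^{-p}\iota\CD$. Hence $\iota\CL_\eta=\CL_{\zeta^{-p}\eta}$, that is,
\begin{equation}\label{galois}
\Pi(\zeta^{-p}\eta)(\tau)=\sigma^\epsilon\,\Pi(\eta)(\zeta\tau)\,\sigma^\epsilon .
\end{equation}
The numbers $-1$ and $\zeta^{-p}$ generate the group $\Gamma$ of all $2k$-th roots of unity. Therefore $\Gamma$ acts on $\Sigma$ by $\eta\mapsto c\eta$. This action is free on $\Sigma^\circ$ and preserves $e$.

\subsection{Proof of Step 2}

Consider the holomorphic one-forms $\omega$ on $\Sigma$ which satisfy
\begin{equation}\label{character}
c^*\omega=c^{-1}\omega\qquad\hbox{for all }c\in\Gamma .
\end{equation}
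They form a space of dimension at least $g-1$. Indeed, let $q:\Sigma\to C=\Sigma/\Gamma$ be the quotient map. Every component of $C$ covers $M$ and so has genus at least $g$. The sheaf $q_*\mathcal O_\Sigma$ is a sum of line bundles $L^{-1}$, one for each character of $\Gamma$. Multiplication gives an injection $L^{-2k}\to\mathcal O_C$, so $\deg L\geq0$ on each component. By duality the eigensheaves of $q_*K_\Sigma$ are the $K_C\otimes L$. The bound now follows from the Riemann--Roch theorem.

Choose such forms $\omega_1,\dots,\omega_{g-1}$, orthonormal for the product $i\int_\Sigma e\,\omega\wedge\bar\omega'$. Let $\varphi_a$ be a closed form which is cohomologous to $\omega_a$ on $\Sigma$ and has compact support in $\Sigma^\circ$. By averaging over $\Gamma$ we may assume that $\varphi_a$ also satisfies \eqref{character}.

For $\varphi\in\{\varphi_a,\bar\varphi_a\}$ we define a formal one-form on $M$ by summing over the sheets:
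\[
\xi_\varphi=\sum_{\eta\neq0}\varphi(\eta)\,\Pi(\eta).
\]
It is $\nabla^\lambda$-closed. Since $\varphi$ is odd under $\eta\mapsto-\eta$, \eqref{adjoint} shows that $\xi_\varphi$ takes values in the adjoint bundle. Since $\Pi(\eta)\Pi(\eta')=0$ for $\eta\neq\eta'$,
\[
\Omega(\xi_\varphi,\xi_{\varphi'})=\int_\Sigma e\,\varphi\wedge\varphi' .
\]
This integral depends only on the cohomology classes of $\varphi$ and $\varphi'$. So the $2g-2$ forms $\xi_\varphi$ have a constant invertible Gram matrix.

\subsection{Proof of Step 3}

Let $\vartheta_i=\tr(\Pi(\eta)\alpha_i)$, a formal one-form on $\Sigma^\circ$. Then
\[
\Omega(\xi_\varphi,\alpha_i)=\int_\Sigma\varphi\wedge\vartheta_i .
\]

(1) We first compute the leading term. Let $s$ be a local frame of $\CL_\eta$, depending holomorphically on $t$, and let $s^\flat=s^{-1}\Pi(\eta)$ be its left inverse. Write $\nabla^\lambda s=s\theta$. Then
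\[
\nabla^\lambda s^\flat=-\theta s^\flat,\qquad\tr\theta=\tau^{-p}e\,\eta+O(\tau^{1-p}).
\]
Differentiating $\nabla^\lambda s=s\theta$ with respect to $t_i$ gives
\[
\alpha_is+\nabla^\lambda\partial_is=(\partial_is)\theta+s\,\partial_i\theta .
\]
We multiply by $s^\flat$ and take the trace:
\[
\vartheta_i=\partial_i\tr\theta-du_i,\qquad u_i=\tr(s^\flat\partial_is).
\]
A change of frame $s\mapsto sX$ adds $\partial_i\log\det X$ to $u_i$, and this term has no pole in $\tau$. So the polar part of $u_i$ is globally defined on $\Sigma^\circ$. By Stokes' theorem,
\begin{equation}\label{leading}
\Omega(\xi_\varphi,\alpha_i)=\tau^{-p}\int_\Sigma e\,\varphi\wedge\partial_i\eta+O(\tau^{1-p}).
\end{equation}

(2) Next we use the symmetry. We have $\alpha_i(\tau)=\sigma^\epsilon\alpha_i(\zeta\tau)\sigma^\epsilon$. Together with \eqref{galois} this gives
\[
\vartheta_i(\zeta\tau)=c^*\vartheta_i(\tau),\qquad c=\zeta^{-p}.
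\]
Now $c^*\varphi_a=c^{-1}\varphi_a$ and $c^*\bar\varphi_a=c\,\bar\varphi_a$. So the substitution $\tau\mapsto\zeta\tau$ multiplies $\Omega(\xi_{\varphi_a},\alpha_i)$ by $\zeta^{-p}$, and $\Omega(\xi_{\bar\varphi_a},\alpha_i)$ by $\zeta^p$. Hence the first series contains only powers $\tau^j$ with $j\equiv-p\pmod{2k}$. The second contains only powers with $j\equiv p\pmod{2k}$. In both cases $j\geq-p$, by \eqref{leading}.

In the first series the coefficient of $\tau^{-p}$ is $\int_\Sigma e\,\omega_a\wedge\partial_i\eta$. It vanishes, because both forms are holomorphic. In the second series the exponent $p-2k$ cannot occur, because $p-2k<-p$ by \eqref{less}. Thus
\[
\Omega(\xi_{\varphi_a},\alpha_i)=O(\tau^{2k-p}),\qquad\Omega(\xi_{\bar\varphi_a},\alpha_i)=O(\tau^p),
\]
and both exponents are positive.

(3) The Gram matrix of the $b+2g-2$ closed forms $\alpha_i$, $\xi_{\varphi_a}$, $\xi_{\bar\varphi_a}$ therefore has entries in $\C[[\tau]]$. At $\tau=0$ it is block diagonal and invertible. Since $\Omega$ descends to cohomology, these forms are linearly independent in the formal cohomology of the adjoint bundle at $t_0$. By Lemma \ref{formal}(1) this space has dimension $h$. But $b+2g-2\geq h+2$ by \eqref{many}. This contradiction proves the Claim. \qed

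\section{Existence of Willmore immersions in even-dimensional spheres}

In this section we prove Theorem \ref{existence}. A prime denotes the covariant derivative along a fixed non-zero meromorphic vector field on $M$. In local arguments it denotes $\nabla_z$. For a meromorphic section $a$ we put
\[
A_j(a)=\Span\{a,a',\dots,a^{(j-1)}\}
\]
over the field $\C(M)$. We identify this space with the holomorphic subbundle which it generates.

\subsection{Isotropic osculating spaces}

\begin{lemma}\label{count}
Let $E$ be a flat orthogonal bundle of rank $r>2l$, where $l\geq1$. Assume that its real form is positive definite, or that it is Lorentzian without a parallel real null line. Then $E$ has a meromorphic section $a$ such that $A_l(a)$ is isotropic of rank $l$.
\end{lemma}

\begin{proof}
Let $U$ be a parallel isotropic subbundle of maximal rank $k\geq0$. By assumption the Hermitian form is positive definite on $U$. So there is a parallel decomposition $E=U\oplus E_0\oplus\bar U$, with $E_0=(U\oplus\bar U)^\perp$.

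Fix a cyclic vector $a_-$ of $\bar U$ over $\C(M)$, with $a_-=0$ if $k=0$. Fix also a point $x\in M$. We look for $a=a_-+a_0+a_+$, where
\[
a_0\in H^0(E_0(d\cdot x)),\qquad a_+\in H^0(U(2d\cdot x)).
\]
By the Riemann--Roch theorem there are $(r-2k)d+2kd-O(1)=rd-O(1)$ unknowns as $d\to\infty$. We impose the equations
\[
(a^{(i)},a^{(i)})=2(a_-^{(i)},a_+^{(i)})+(a_0^{(i)},a_0^{(i)})=0,\qquad 0\leq i<l .
\]
By differentiation they imply $(a^{(i)},a^{(j)})=0$ for $i+j\leq2l-1$. In particular $A_l(a)$ is isotropic.

The poles of each left side are bounded by $2d\cdot x$ plus a fixed divisor. So we have imposed at most $2ld+O(1)$ polynomial equations. They are satisfied by $a_0=a_+=0$. Hence the variety of solutions has dimension at least $(r-2l)d-O(1)$.

Suppose that $a$ is a solution with $\rk A_l(a)<l$. Then $A_l(a)$ is parallel and isotropic. It projects onto $\bar U$, because $a_-$ is cyclic. By the maximality of $k$ it is the graph of a parallel homomorphism $\bar U\to E_0\oplus U$, and this homomorphism determines $a$. So these solutions lie in a finite-dimensional space which does not depend on $d$. For large $d$ there is therefore a solution with $\rk A_l(a)=l$.
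\end{proof}

\begin{proof}[End of the proof of Theorem \ref{calabi}]
Let $n=2m$ and $\rho\in\CR$. Lemma \ref{count} gives a holomorphic isotropic subbundle $A=A_m(a)$ of rank $m$, with $\nabla_zA\subset A^\perp$. The orientation singles out a real unit section $f$ orthogonal to $A\oplus\bar A$. Then $A$ and $\bar A$ are $D$-parallel in $f^\perp$, and $f_{\zb}\in A$. So $f$ is weakly conformal, and $D_zf_{\zb}=D_{\zb}f_z\in A\cap\bar A=0$. Thus $f$ is harmonic and superminimal. It is not constant, since $\rho$ is irreducible.
\end{proof}

From now on $n=2m\geq4$, and $\rho:\pi_1(M)\to SO^+(1,2m+1)$ is arbitrary.

\begin{corollary}\label{osculating}
There is a meromorphic section $a$ of $E$ such that $A_{m-1}(a)$ is isotropic and $\rk A_m(a)=m$.
\end{corollary}

\begin{proof}
If $E$ has no parallel real null line, apply Lemma \ref{count} with $l=m$.

Otherwise let $L$ be such a line. Apply the lemma with $l=m-1$ to the positive definite bundle $L^\perp/L$, which has rank $2m$. This gives a section $a_1$. For every meromorphic lift $a\in L^\perp$ of $a_1$, the space $A_{m-1}(a)$ is isotropic of rank $m-1$. If $\rk A_m(a_1)=m$, we are done. If not, then $Qa_1=0$ for a monic differential operator $Q$ of order $m-1$ over $\C(M)$, and so $Qa\in L$. By adding a suitable meromorphic section of $L$ to $a$ we achieve $Qa\neq0$. Then $\rk A_m(a)=m$.
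\end{proof}

\subsection{General position}

\begin{lemma}\label{general}
Let $\CP\to M$ be a holomorphic bundle of projective spaces of positive dimension. Let $J^1\CP$ be the manifold of one-jets of its holomorphic sections. If $Z\subset J^1\CP$ is a countable union of submanifolds of real codimension at least three, then $\CP$ has holomorphic sections of arbitrarily large degree whose one-jets avoid $Z$.
\end{lemma}

\begin{proof}
Write $\CP=\mathbb P(U)$ for a vector bundle $U$. Twist $U$ by a line bundle of large degree, so that $H^0(U)$ generates the one-jets at every point. Since $\rk U\geq2$, the nowhere vanishing sections form a non-empty open set $X\subset H^0(U)$. The jet map $M\times X\to J^1\CP$ is a submersion. So the preimage of $Z$ is a countable union of submanifolds of dimension less than $\dim X$. Its projection to $X$ has measure zero.
\end{proof}

We apply this as follows. Let $A\subset E$ be a holomorphic isotropic subbundle. The maximal isotropic subspaces which contain $A$ fall into two families, and the monodromy preserves each family. Let $\CP$ be one of them. Its vertical tangent space at $I$ is $\Lambda^2(I/A)^*$. The one-jets of sections with the value $I$ are parametrized by $\beta$, which varies in an affine space over $\Lambda^2(I/A)^*$. If $\rk A=m-1$, then $\CP$ is a $\mathbb P^1$-bundle and $J^1\CP$ has real dimension $6$. In both this case and the next, $\deg I\to-\infty$ as the degree of the section grows.

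If $m=2$ and $A=0$, then $\CP$ is a $\mathbb P^3$-bundle and every section is a null curve. This is the classical twistor construction in $S^4$, see \cite{BFLPP}. The condition $\beta(Y,\cdot)=0$ has real codimension four. So Lemmas \ref{general} and \ref{twistor} prove Theorem \ref{existence} for $n=4$.

\subsection{Removal of the branch points}

Let $m\geq3$. For a null curve $I$ with $\beta\not\equiv0$, let $F\subset I$ be the holomorphic subbundle of rank $m-1$ which equals $\ker\beta$ outside the zeros of $\beta$. Then $F'\subset I$. We call $I$ {\em admissible} if neither $y_I$ nor $F$ is parallel. By \eqref{critical}, the first condition already implies $\beta\not\equiv0$.

\begin{lemma}\label{start}
There is an admissible null curve.
\end{lemma}

\begin{proof}
Let $a$ be as in Corollary \ref{osculating}, and put $A=A_{m-1}(a)$. Let $I\supset A$ be a section of one of the $\mathbb P^1$-bundles above. The kernel of $\beta$ contains $A_{m-2}(a)$, which has corank three in $I$. So $I$ is a null curve.

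The bundle $A$ contains no non-zero local parallel section. Indeed, if $\sum_{i\leq j}c_ia^{(i)}$ were parallel, with $j\leq m-2$ and $c_j\neq0$, then $a^{(j+1)}\in A_{j+1}(a)$. This contradicts $\rk A_m(a)=m$. So if every fibre of $A$ contains a real null line, then $y_I\subset A$ is not parallel.

Otherwise choose $z_0$ such that $A(z_0)$ contains no real null line. For each value $I(z_0)$, at most one one-jet satisfies $\beta(Y,\cdot)=0$. These jets form a set of real dimension at most two. By Lemma \ref{general} we can avoid them, and then $y_I$ is not parallel.

Finally $a\in F$, because $m\geq3$. If $F$ were parallel, it would contain $A_m(a)$, whose rank is too large.
\end{proof}

Let $I$ be admissible and $z_0\in M$. Let $Y_0$ be a local parallel section which spans $y_I$ at $z_0$. We define $\nu(z_0)\geq1$ to be the order of vanishing at $z_0$ of the holomorphic section $(Y_0,\cdot)|_I$ of $I^*$. It is finite, since $y_I$ is real analytic and not parallel.

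By \eqref{critical}, $\nu=1$ exactly where $y_I$ is immersed. The sets $\{\nu\geq j\}$ are closed and real analytic. They decrease to the empty set, so $\nu$ is bounded on $M$. Moreover $\{\nu\geq2\}$ has real dimension at most one.

\begin{lemma}\label{move}
Let $I$ be admissible. There are admissible unramified null curves $\tilde I$ of arbitrarily negative degree. If $I$ is unramified, they can be chosen such that
\[
\tilde\nu=\max\{1,\nu-1\}\qquad\hbox{at every point of }M .
\]
\end{lemma}

\begin{proof}
Let $\CP$ be the $\mathbb P^1$-bundle of maximal isotropic subspaces $\tilde I\supset F$ in the family opposite to that of $I$. Such a subspace is determined by $H=I\cap\tilde I$, which can be any hyperplane of $I$ containing $F$.

Let $\tilde I$ be a holomorphic section of $\CP$, and write locally $\tilde I=H\oplus\C v$. On $H$ the form $\tilde\beta$ agrees with $\beta$. It vanishes there, because $F$ has corank one in $H$. So $\tilde I$ is a null curve, and $\tilde\beta$ is determined by the linear form
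\[
\phi(w)=(w',v),\qquad w\in H .
\]
Where $\phi\neq0$ we have $\ker\tilde\beta=\ker\phi\subset H$. For $w\in F$, the equation $\phi(w)=0$ says that $w'\in H$, which is a condition on the value of $\tilde I$ alone. For $w\notin F$, $\phi(w)$ is a non-constant affine function of the derivative of $\tilde I$.

Using Lemma \ref{general} we avoid the following three sets of one-jets. Each is a countable union of submanifolds of real dimension at most three.

(a) {\it The jets with $\phi=0$.} Here the derivative is determined by the value. The value is determined as well, except at the zeros of the map $F\to I/F$, $w\mapsto w'$. These zeros are finite in number, because $F$ is not parallel. So this set has dimension at most two.

(b) {\it The jets with $y_I\not\subset F$, $y_I\subset H$ and $\phi(Y)=0$.} Here both the value and the derivative are determined. So this set has dimension two.

By (a), $\tilde I$ is unramified. At every point where $y_I\not\subset F$, the map $y_{\tilde I}$ is immersed. For otherwise $y_{\tilde I}\subset\ker\phi\subset I$, hence $y_{\tilde I}=y_I$, and this is excluded by (b). Such points exist by \eqref{critical}, so $y_{\tilde I}$ is not parallel. If $\tilde F=\ker\phi$ were parallel, it would lie in $\ker\beta$ and so be equal to $F$, which is not parallel. Hence $\tilde I$ is admissible.

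(c) Assume now that $I$ is unramified. We have just seen that $\tilde\nu=1$ where $\nu=1$. Let $\nu=\nu(z_0)\geq2$. For a holomorphic section $w$ of $F$ we have $(Y_0,w)'=(Y_0,w')$ with $w'\in I$. So $(Y_0,w)$ vanishes to order at least $\nu+1$. Hence the leading coefficient of $(Y_0,\cdot)|_I$ is a non-zero linear form on the plane $I(z_0)/F(z_0)$. {\it We exclude the jets for which $H(z_0)/F(z_0)$ is the kernel of this form.} The kernel depends analytically on $z_0$ along each level set of $\nu$, and the derivative is free. So the excluded set has dimension at most $1+2=3$.

There is then a holomorphic section $w$ of $H$ such that $(Y_0,w)$ has order exactly $\nu$. As $w'\in H^\perp=I\oplus\C v$, we can write $w'=w_1+cv$ with $w_1\in I$. Since $I$ is unramified and $w(z_0)\notin F$, we have $c(z_0)\neq0$. Therefore
\[
c\,(Y_0,v)=(Y_0,w)'-(Y_0,w_1)
\]
shows that $(Y_0,v)$ has order exactly $\nu-1\geq1$. On $H$ the form $(Y_0,\cdot)$ has order at least $\nu$. So $Y_0(z_0)\in\tilde I(z_0)$ spans $y_{\tilde I}$ at $z_0$, and $\tilde\nu(z_0)=\nu-1$.
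\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
The case $n=4$ was treated in Section 6.2. For $n\geq6$ we start with the curve of Lemma \ref{start}. One application of Lemma \ref{move} makes it unramified. Since $\nu$ is bounded, finitely many further applications give a null curve $I$ with $\nu\equiv1$ and of arbitrarily negative degree. By Lemma \ref{twistor}, $y_I$ is a Willmore immersion of twistor type with monodromy $\rho$. Its energy is $2\pi(2g-2-\deg I)$.
\end{proof}

\section{Appendix: Proofs of Lemmas \ref{families} and \ref{formal}}

\begin{proof}[Proof of Lemma \ref{families}]
Fix a pair $(\rho_0,V_0)$. Choose a finite cover of $M$ on which the flat bundles have constant transition functions $\rho(\gamma_{ij})$. A partition of unity gives bundle maps $\Theta_\rho:E_{\rho_0}\to E_\rho$, which are analytic in $\rho$ and equal to the identity for $\rho=\rho_0$. For $\rho$ near $\rho_0$, the maps $\Theta_\rho(\Theta_\rho^*\Theta_\rho)^{-1/2}$ are isometries. In this way we obtain an analytic family of flat connections $\nabla_\rho$ on a fixed bundle.

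The subbundles near $V_0$ are the $e^uV_0$, where $u$ is a small real skew endomorphism which anticommutes with $\sigma$. Equivalently, we keep $V_0$ fixed and use the connection $e^{-u}\nabla_\rho e^u$. Harmonicity is then a determined elliptic system of second order for $u$. It defines an analytic map between Sobolev spaces of high order, and its linearization in $u$ is Fredholm. By the Lyapunov--Schmidt reduction, the solutions $(\rho,u)$ near $(\rho_0,0)$ form the zero set of finitely many analytic functions on a finite-dimensional analytic manifold $X$. Nilpotency is the vanishing of further analytic functions on $X$, namely the entries of $\Phi_z^r$ at the points of $M$. By separability, countably many such $X$ cover all pairs.

It remains to decompose a common zero set $Z$ of analytic functions on a connected analytic manifold $X$. We show by induction on $\dim X$ that $Z$ is a countable union of analytic submanifolds, on each of which the map to $\CR$ has constant rank. If $Z=X$, we take the open set where the rank is maximal; its complement is a proper analytic subset. Every proper analytic subset is covered by countably many smooth analytic hypersurfaces. Indeed, if $f\not\equiv0$ vanishes on it, we can use in local coordinates the hypersurfaces $\{\partial^\mu f=0,\ d\,\partial^\mu f\neq0\}$. We restrict all functions to these hypersurfaces and apply the induction hypothesis. This proves (1).

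An analytic parametrization of one of these submanifolds extends locally to complex parameters. The extended $u$ solves the complexified elliptic system. By elliptic regularity it is smooth, with locally uniform bounds on all derivatives. This proves (2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{formal}]
Multiplying forms of type $(i,j)$ by $\lambda^i$ conjugates the differential of $\nabla^\lambda$ into $d_0+\lambda d_1$, where
\[
d_0=D^{0,1}+\Phi',\qquad d_1=D^{1,0}+\Phi'' .
\]
We have $d_0^2=0$. The symbol of $d_0$ is that of $\bar\partial$, so this complex is elliptic. Hodge theory gives a projection $P$ onto a finite-dimensional space $\mathcal H$ of harmonic forms, and an operator $\mathcal G$ of order $-1$, such that
\[
1-P=d_0\mathcal G+\mathcal Gd_0,\qquad\mathcal G^2=P\mathcal G=\mathcal GP=0 .
\]
By the homological perturbation lemma \cite{Cr}, whenever $1+\lambda\mathcal Gd_1$ is invertible, its inverse is a homotopy equivalence from $(\mathcal H,\delta_\lambda)$ to the complex with differential $d_0+\lambda d_1$. Here
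\[
\delta_\lambda=\lambda Pd_1(1+\lambda\mathcal Gd_1)^{-1}.
\]
This applies to formal series in $\tau$. It also applies to small $\lambda\in\C$ on Sobolev completions, since $\mathcal Gd_1$ has order zero. These completions have the same cohomology as the smooth complex.

So both cohomologies are computed by the finite matrix $\delta_\lambda$, which is holomorphic near $\lambda=0$. In each degree its rank over $\C((\tau))$ equals its rank for all small $\lambda\neq0$. This proves (1). Under the assumption of (2), the kernel of $\delta_\lambda$ in degree zero has a holomorphic section which is not identically zero. Applying $(1+\lambda\mathcal Gd_1)^{-1}$ to it gives the required family.
\end{proof}

\end{document}
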